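\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\pc}{\mathcal{PC}}
\newcommand{\cone}{\mathcal C}
\newcommand{\ray}{\mathcal R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\tv}{\tilde v}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Ergodicity and area of neutral quadratic Julia sets]{Ergodicity and area of quadratic Julia sets with a neutral fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

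\begin{abstract}
We study typical orbits of $P_\alpha(z)=e^{2\pi i\alpha}z+z^2$ with no high type assumption. For every irrational $\alpha$ we prove that $P_\alpha$ is ergodic with respect to area on its Julia set, and that almost every orbit there accumulates on the whole post-critical set. We also prove that a Cremer Julia set in this family has positive area whenever the partial quotients of $\alpha$ do not grow like a tower of exponentials. For instance, a bound by any fixed iterate of the exponential function is enough. The proofs combine the bounds of Dudko and Lyubich with estimates for the Green's functions of almost invariant neighborhoods of the post-critical set.
\end{abstract}
\maketitle

\section*{Introduction}
Let $\alpha=[0;a_1,a_2,\dots]$ be irrational, with convergents $p_n/q_n$, and let
\[P_\alpha(z):=e^{2\pi i\alpha}z+z^2.\]
Write $J(P_\alpha)$ for the Julia set and $\pc(P_\alpha)$ for the closure of the orbit of the critical value. Lyubich \cite{Ly83} showed that almost every orbit in $J(P_\alpha)$ converges to $\pc(P_\alpha)$. This leaves two basic questions. For which $\alpha$ does $J(P_\alpha)$ have positive area? When it does, how does a typical orbit behave?

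Put $\alpha_n:=[0;a_{n+1},a_{n+2},\dots]$ and $\mathcal B(\alpha):=\sum_{n\ge0}\alpha_0\cdots\alpha_{n-1}\log(1/\alpha_n)$. By the theorems of Brjuno and Yoccoz \cite{Yo}, the origin is the center of a Siegel disk if $\mathcal B(\alpha)<\infty$, and is a Cremer point otherwise. Petersen and Zakeri \cite{PZ} proved that the area is zero when $\log a_n=O(\sqrt n)$. Buff and Ch\'eritat \cite{BC} constructed examples of positive area of both kinds. Whether a Cremer Julia set can have zero area is an open problem \cite{Che}. The first explicit condition for positive area is due to Qiao and Qu \cite{QQ}. It asks that the $a_n$ be bounded, except in clusters of bounded length that lie far apart.

On the second question, Cheraghi \cite{Ch13,Ch19} treated the numbers of high type, for which all $a_n$ exceed a large constant. He proved that $\pc(P_\alpha)$ has zero area and is the limit set of almost every point of $J(P_\alpha)$. The statistics of these orbits were described in \cite{AC}. Lim \cite{Lim} recently extended the zero area statement to every $\alpha$. Our first theorem extends the statement on limit sets to every irrational $\alpha$, and adds ergodicity. To our knowledge, ergodicity was not known for any map in this family whose Julia set has positive area.

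\begin{main}\label{A}
Let $\alpha$ be any irrational number.
\begin{itemize}
\item[i.] If $X\subset J(P_\alpha)$ is measurable and $P_\alpha^{-1}(X)=X$, then $X$ or $J(P_\alpha)\setminus X$ has zero area.
\item[ii.] Almost every point of $J(P_\alpha)$ has limit set $\pc(P_\alpha)$.
\end{itemize}
\end{main}

\begin{maincor}\label{B}
Both statements hold for every quadratic polynomial that is not infinitely renormalizable.
\end{maincor}

For the first question we measure the towers of exponentials that occur in the expansion of $\alpha$. Let $\hgt(n,n')$ be the largest $s\ge0$ for which there are indices $n<j_1<\dots<j_s\le n'$ with $a_{j_k}\ge\exp^{\circ k}(1)$ for all $k$.

\begin{main}\label{C}
There is an absolute constant $C_*$ with the following property. Suppose there are integers $n_0<n_1<\cdots$, with non-decreasing differences, such that
\[n_{k+1}-n_k\ge C_*^{\,1+\hgt(n_k,\,n_{k+3})}\qquad\text{for all }k.\]
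If $P_\alpha$ has a Cremer point, or a Siegel disk whose boundary does not contain the critical point, then $J(P_\alpha)$ has positive area.
\end{main}

Let $\log^*a$ be the largest $k$ with $\exp^{\circ k}(1)\le a$. For every $M\ge1$, the number $\hgt(n,n')$ is at most $\log^*M$ plus the number of $j\in(n,n']$ with $a_j>M$. Taking the $n_k$ in arithmetic progression therefore recovers the theorems of \cite{QQ}. Taking $n_k=2^{k+k_0}$ with $k_0$ large gives a condition on growth alone.

\begin{maincor}\label{D}
There is an absolute constant $\delta_*>0$ such that the conclusion of Theorem~\ref{C} holds whenever $\log^*a_n\le\delta_*\log n$ for all large $n$. In particular, if $P_\alpha$ has a Cremer point and $a_n\le\exp^{\circ k}(n)$ for some $k$ and all $n$, then $J(P_\alpha)$ has positive area.
\end{maincor}

For example, one may take $a_{n+1}=2^{q_n}$ for a sufficiently sparse infinite set of $n$, and $a_{n+1}=n+1$ otherwise. Theorem~\ref{C} does not reach all Cremer parameters, nor the Baire generic ones. The area problem remains open for those. In the opposite direction, the proof of Theorem~\ref{A} yields a criterion for zero area.

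\begin{main}\label{E}
If $\liminf_n\mathcal B(\alpha_n)<\infty$, then $J(P_\alpha)$ has zero area.
\end{main}

Our one deep input is the Uniform Bounds Theorem of Dudko and Lyubich \cite{DL}. From it we build nested Jordan domains $Z_m$ around the post-critical set. They are a smooth variant of the pseudo-Siegel disks of \cite{DL}, and their boundaries resemble the quasi-invariant curves of P\'erez-Marco \cite{PM}. The external map used to define them is studied in depth in \cite{DLim,DLL}. We derive the facts we need about it directly. The almost invariance of $Z_m$ is proved in Section~\ref{S5} by counting hyperbolic area in a finitely punctured plane. For the use of hyperbolic area in holomorphic dynamics, see \cite{Ye}.

Theorem~\ref{A} follows the strategy of showing that an invariant set has density close to one near the critical point \cite{BL,Pr}. The difficulty is that a typical orbit may jump over many levels. By comparing the Green's functions of the $Z_m$ we find infinitely many levels that all typical orbits detect. As in \cite{Ch13,Ch19,Lim}, they detect them through holes in parabolic fjords.

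For Theorem~\ref{C} we use a recursive inequality for escape probabilities, of the kind introduced by Avila and Lyubich \cite{AL08,AL22}; compare \cite{QQ}. A very large partial quotient destroys only a definite fraction of the area of a rotation domain, a phenomenon that goes back to \cite{BC}. The new point is Proposition~\ref{trap}. The surviving points are exponentially deeper than before, so only a tower of exponentials can cause repeated losses.

\subsection*{Notation and conventions}
\begin{itemize}
\item[--] $f:=P_\alpha$ has critical point $c$, critical value $v$ and Julia set $J$. Thus $f(z)-v=(z-c)^2$. Its Siegel disk is $\Delta$, which is empty in the Cremer case. Every bounded Fatou component eventually maps onto $\Delta$.
\item[--] $\theta:=-\alpha$, $\beta_m:=|q_m\alpha-p_m|$ and $b_m:=\sum_{n\ge m}\beta_n$. We have $\beta_{m-1}=a_{m+1}\beta_m+\beta_{m+1}$, $\beta_m\le b_m\le4\beta_m$ and $b_{m+1}\le\frac34b_m$. Any $q_{m+1}$ consecutive multiples of $\theta$ cut $\R/\Z$ into arcs of length between $\beta_m$ and $2\beta_m$.
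\item[--] The letter $C$ and the constants implied by $\lesssim$, $\asymp$ and ``bounded'' are absolute, unless we indicate otherwise. Statements about a level $m$ are made for large $m$, and the threshold may depend on $\alpha$.
\item[--] $d$ is hyperbolic distance in the upper half plane $\HH$, or in the domain $W$ defined below. $B(z,r)$ is a Euclidean disk and $|S|$ is Euclidean area.
\item[--] The \emph{slit plane} over an open interval $I$ is $(\C\setminus\R)\cup I$.
\end{itemize}

\section{Preliminaries on the external map}
\subsection{Real bounds}
If $\alpha$ is of bounded type, then $\overline\Delta$ is a quasidisk with $c$ on its boundary, and $f$ is conjugate to a rotation on it \cite{Do}.

\begin{thm}[Dudko--Lyubich {\cite[Theorem 1.1]{DL}}]\label{DL}
Let $\alpha$ be of bounded type and $x\in\partial\Delta$. Let $I\subset\partial\Delta$ be the combinatorially shortest arc from $x$ to $f^{q_m}(x)$, and let $3I$ be its union with the two adjacent arcs of the same kind. The family of curves in $\hat\C\setminus\Delta$ joining $I$ to $\partial\Delta\setminus3I$ has extremal width bounded by an absolute constant.
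\end{thm}

\begin{propo}\label{model}
For every irrational $\alpha$ there is a full continuum $H$ containing $0$ and $c$, with $f(H)\subset H$, and with the following structure. There are a holomorphic universal covering $\Pi:\HH\to W:=\C\setminus H$ with deck group $\Z$, a univalent map $\Psi:\HH\to\HH$, and an increasing homeomorphism $\eta$ of $\R$ with $\eta(0)=0$ and $\eta(t+1)=\eta(t)+1$. With $\tv:=\eta(\theta)$, they satisfy:
\begin{itemize}
\item[i.] $f\circ\Pi\circ\Psi=\Pi$ and $\Psi(\zeta+2)=\Psi(\zeta)+1$;
\item[ii.] $\Psi$ extends by reflection to the slit plane over $(\tv,\tv+1)$, and $\Psi(\eta(t+\theta))=\eta(t)$ for $0<t<1$;
\item[iii.] $\eta(t+\beta_m)-\eta(t)\asymp\eta(t)-\eta(t-\beta_m)$ for all $t$ and all $m\ge6$.
\end{itemize}
\end{propo}
\begin{proof}
For bounded type take $H=\overline\Delta$. Define $\eta$ so that $\Pi(\eta(t))$ has internal angle $-t$, measured from $c$. The set $f^{-1}(H)$ consists of $H$ and a second closed disk attached at $c$, and $f:f^{-1}(W)\to W$ is a double covering of punctured disks. Lifting it gives i and ii.

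The preimage in $\partial\Delta$ of an arc of $\partial\Delta$ carries at least half of its harmonic measure from $\infty$. For $m\ge6$ the preimage of $3I$ is disjoint from $3I$. So $\partial\Delta\setminus3I$ has at least half the harmonic measure of $I$. If a neighbor of $I$ had much smaller measure than $I$, the width in Theorem~\ref{DL} would be large. This proves iii.

In general, approximate $\alpha$ by $[0;a_1,\dots,a_k,1,1,\dots]$. By iii and $\beta_{m+2}\le\beta_m/2$, for fixed $m$ and large $k$ the image under $\eta$ of an interval of length $\beta_m$ has length between $C^{-q_{m+1}}$ and $Ce^{-m/C}$. So the maps $\eta$ subconverge to a homeomorphism. Along a further subsequence the closed Siegel disks converge to an $f$-invariant continuum, and we let $H$ be its filling. The maps $\Pi$ subconverge by Carath\'eodory's theorem, and the maps $\Psi$ subconverge to a univalent map by ii. All three properties pass to the limit.
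\end{proof}

Note that $\pc(f)\subset H$. Since $\partial\Delta\subset\pc(f)$, also $\Delta\subset H$. By i, every branch of $f^{-n}$ on $W$ lifts to a univalent self-map of $\HH$. Such a \emph{lift} does not increase $d$. By Koebe's theorem, its hyperbolic derivative varies by a factor at most $e^{CR}$ on a ball of radius $R$.

Define $\ell_m(x)>0$ by $\eta^{-1}(x+\ell_m(x))-\eta^{-1}(x-\ell_m(x))=2b_m$. This function is $1$-Lipschitz. Property iii gives $\ell_m(\eta(t))\asymp\eta(t+\beta_m)-\eta(t)$ and $\ell_m-\ell_{m+1}\gtrsim\ell_m$. Smoothing $\ell_m$ at a small multiple of its own scale, we obtain $1$-periodic functions $\lambda_m\asymp\ell_m$ with
\[|\lambda_m'|\lesssim1,\qquad|\lambda_m''|\lesssim1/\lambda_m,\qquad\lambda_{m+1}\le\kappa\lambda_m,\]
where $\kappa<1$ is absolute. Put
\[y_m(t):=\lambda_m(\eta(t)),\qquad\zeta_m(t):=\eta(t)+iy_m(t),\qquad z_m(t):=\Pi(\zeta_m(t)).\]
The points $z_m(t)$ trace a Jordan curve $\Gamma_m$, which bounds a domain $Z_m$. These domains decrease to $H$. Replacing $\lambda_m$ by $\delta\lambda_m$ defines $Z_m^\delta$.

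An interval of length $\beta_m$ in $t$ gives an arc of $\Gamma_m$ of hyperbolic length $\asymp1$. Since $\lambda_m$ is Lipschitz, a point $x+iy$ within distance $R$ of its graph has $\lambda_m(x)\le Ce^{CR}y$. Hence
\begin{equation}\label{sep}
d(\Gamma_m,\Gamma_n)\ge|m-n|/C-C.
\end{equation}
It follows that the unit hyperbolic balls about the points $\zeta_m(t)$ have bounded overlap, when $m$ varies and $t$ runs through a $\beta_m$-separated set for each $m$.

\subsection{Inverse branches}
For $k\in\Z$ and $t\in[k,k+1)$ put $\Phi_{t,1}(\zeta):=\Psi(\zeta-k)+k$, and let
\[\Phi_{t,j}:=\Phi_{t,1}\circ\Phi_{t+\theta,1}\circ\dots\circ\Phi_{t+(j-1)\theta,1}.\]
This is the lift of $f^{-j}$ that follows the real orbit from $\eta(t+j\theta)$ back to $\eta(t)$. The two branches at $\tv$ are $\Psi_+:=\Psi$ and $\Psi_-(\zeta):=\Psi(\zeta-1)$. Call a time $l$ \emph{critical} for $t$, at level $m$, if $\dist(t+l\theta,\Z)<2\beta_m$. Among $2q_{m+1}$ consecutive times, at most eight are critical.

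\begin{lem}\label{branches}
\begin{itemize}
\item[i.] If no time $0\le l<j$ is critical for $t$, then $\Phi_{t,j}$ is univalent on the slit plane over $\eta((t+j\theta-2\beta_m,t+j\theta+2\beta_m))$. Its derivative at $\eta(t+j\theta)$ is $\asymp y_m(t)/y_m(t+j\theta)$.
\item[ii.] If $|\zeta-\tv|\asymp y_m(\theta)$ and $0\le\arg(\zeta-\tv)\le3\pi/4$, then $|\Psi_+(\zeta)|\asymp y_m(0)$ and $|\Psi_+'(\zeta)|\asymp y_m(0)/y_m(\theta)$. The same holds for $\Psi_-$ when $\pi/4\le\arg(\zeta-\tv)\le\pi$.
\item[iii.] For all $t$ and $0\le j\le2q_{m+1}$, the map $\Phi_{t,j}$ sends $\zeta_m(t+j\theta)$ to a point at bounded distance from $\zeta_m(t)$, with hyperbolic derivative $\asymp1$.
\end{itemize}
\end{lem}
\begin{proof}
Parts i and ii follow from Proposition~\ref{model} and Koebe's theorem in a slit plane. In ii, the point $\zeta$ is at bounded distance in the slit plane from $\eta([\theta+\beta_m,\theta+2\beta_m])$, whose image is $\eta([\beta_m,2\beta_m])$. The lower bound on $|\Psi_+(\zeta)|$ is the $1/4$-theorem, because $0$ is omitted.

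Every lift satisfies $\Im\Phi(\zeta)\ge|\Phi'(\zeta)|\Im\zeta$. So i gives iii for a stretch with no critical time, and ii gives it for one critical step. In general $\Phi_{t,j}$ is a composition of boundedly many such maps.
\end{proof}

We use Yoccoz's lemma on almost parabolic maps \cite[\S4.1 and Appendix B]{dFdM}. Let $I_1,\dots,I_a$ be consecutive fundamental domains of a $C^3$ diffeomorphism with negative Schwarzian derivative and no fixed point, and let $L$ be their total length. If $I_1$ and $I_a$ have length at least $\sigma L$, then $I_k$ has length $\asymp L/\min(k,a+1-k)^2$, with constants depending only on $\sigma$. Define
\[\nu_m(t):=1+\dist\big(t,\{\theta,2\theta,\dots,q_m\theta\}+\Z\big)/\beta_m\ \le\ a_{m+1}+2.\]

\begin{lem}\label{yoccoz}
We have $y_m(t)\asymp y_{m-1}(t)/\nu_m(t)^2$. In particular $y_m(0)\asymp y_{m-1}(0)$ and $y_m(\theta)\asymp y_{m-1}(\theta)$.
\end{lem}
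\begin{proof}
We may assume $a_{m+1}\ge10$. Put $q=q_m$ and $\Lambda=y_{m-1}/y_m$. For $1\le j\le q$ the map $\Phi_{j\theta,q-j}$ is univalent on the slit plane over $\eta((q\theta-\beta_{m-1},q\theta+\beta_{m-1}))$. Estimate its derivative at $\eta(q\theta)$ in two ways: by Lemma~\ref{branches}-iii at level $m-1$ with Koebe's theorem, and by Lemma~\ref{branches}-i at level $m$. This gives $\Lambda(j\theta)\asymp\Lambda(q\theta)\asymp\Lambda(0)$.

Consider the radial segments $y_m(\theta)\le|\zeta-\tv|\le y_{m-1}(\theta)$ in the two sectors of Lemma~\ref{branches}-ii. Their images under $\Psi_+$ and $\Psi_-$ are disjoint, because $\Psi$ is univalent. They join $|\zeta|\le Cy_m(0)$ to $|\zeta|\ge y_{m-1}(0)/C$ in $\HH$. The sectors have total angle $3\pi/2$, so comparing extremal widths gives
\[\log\Lambda(\theta)\ge\tfrac32\log\Lambda(0)-C.\]
Hence $\Lambda(j\theta)\asymp1$ for $0\le j\le q$.

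Let $I$ be a component of the complement of $\{\theta,\dots,q\theta\}+\Z$. On $\eta(I)$ the map $\eta(t)\mapsto\eta(t-q\theta)$ extends to a self-map of $\HH$ that is not M\"obius, so its inverse has negative Schwarzian derivative. Modulo an integer it shifts $t$ by $\pm\beta_m$. We have just shown that the fundamental domains near the two ends are comparable to $\eta(I)$. Yoccoz's lemma finishes the proof.
\end{proof}

Thus every small radius is comparable to some $y_n(\theta)$. Let $\zeta$ lie in the sector of Lemma~\ref{branches}-ii, with $\varrho:=|\zeta-\tv|/y_m(\theta)\lesssim1$. Applying that lemma at the appropriate level $n$ gives
\begin{equation}\label{holder}
\varrho^C\lesssim\frac{|\Psi_\pm(\zeta)|}{y_m(0)}\lesssim\varrho^{1/C},\qquad
\varrho^C\lesssim|\Psi_\pm'(\zeta)|\,\frac{y_m(\theta)}{y_m(0)}\lesssim\varrho^{-C}.
\end{equation}

\subsection{The critical cone}
Put $\ray:=\Pi(\tv+i\R_{>0})$, $\Sigma:=\{\zeta\in\HH:\tv\le\Re\zeta\le\tv+1\}$ and $r_m:=|z_m(0)-c|$. Recall that near $H$ the hyperbolic density of $W$ is $\asymp1/\dist(z,H)$.

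\begin{lem}\label{cone}
The ray $\ray$ lands at $v$. Let $U:=\C\setminus\overline\ray$.
\begin{itemize}
\item[i.] There is a conformal map $\psi$ from $U$ onto a domain $\cone\subset\HH$ with $f\circ\Pi\circ\psi=\mathrm{id}$. The integer translates of $\cone$ and $\Psi(\Sigma)$ partition $\HH$.
\item[ii.] $\overline\cone\cap\R=\{0\}$, and each point of $\cone$ near $0$ is at bounded distance from some $\zeta_n(0)$.
\item[iii.] $\dist(z_m(0),H)\asymp r_m$ and $|z_m(\theta)-v|\asymp\dist(z_m(\theta),H)\asymp r_m^2$.
\item[iv.] $r_{m+1}\asymp r_m$, and $r_n\lesssim e^{-(n-m)/C}r_m$ for $n\ge m$.
\end{itemize}
\end{lem}
\begin{proof}
The curves $\gamma_\pm(y):=\Psi_\pm(\tv+iy)$ are disjoint. By Lemmas~\ref{branches} and~\ref{yoccoz} they run from $0$ to $i\infty$, leaving $0$ non-tangentially, and $\gamma_\pm(y_m(\theta))$ are at bounded distance from $\zeta_m(0)$. By \eqref{holder}, $\Psi$ maps $\overline\Sigma$ homeomorphically onto the closed region bounded by $\gamma_+$, $[0,1]$ and $\gamma_-+1$. Let $\cone$ be the region between $\gamma_-$ and $\gamma_+$. This gives ii and the partition.

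The points $\Pi(\gamma_\pm(y))$ are the two preimages of one point, so $c$ is their midpoint. Hence $r_m\asymp\dist(z_m(0),H)\to0$ and $r_{m+1}\asymp r_m$. The rest of iii follows from $f(z)-v=(z-c)^2$, since $\Psi$ has hyperbolic derivative $\asymp1$ at $\zeta_m(\theta)$. So $\ray$ lands at $v$, and $\Pi(\cone)$ is one of the two sides of the curve $f^{-1}(\overline\ray)$. This proves i.

Project to $W$ the geodesic between $\gamma_-(y_m(\theta))$ and $\gamma_+(y_m(\theta))$. Together with its image under $z\mapsto2c-z$, it forms a loop with odd winding number about $c$, on which $|z-c|\lesssim r_m$. The same symmetry exchanges $\Pi(\gamma_+)$ and $\Pi(\gamma_-)$. So the loop misses the part of $\Pi(\gamma_+)$ with $y\le y_{m+C}(\theta)$, and therefore encloses it. Thus $r_n\lesssim r_m$ for $n\ge m$. The unit balls about the $z_n(0)$ have bounded overlap, so $\sum_{n\ge m}r_n^2\lesssim r_m^2$ for all $m$. This implies exponential decay.
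\end{proof}

\begin{lem}\label{entry}
If $z\notin Z_m\cup\Pi(\cone)$ and $f(z)\in\overline Z_m$, then $d(z,\Gamma_m)\lesssim1$.
\end{lem}
\begin{proof}
Write $z=\Pi(\Psi(\zeta))$ with $\zeta=\eta(t+\theta)+iy\in\Sigma$ and $y\le y_m(t+\theta)$. If $y/y_m(t+\theta)$ were small, then $|\Psi(\zeta)-\eta(t)|/y_m(t)$ would be small, by Lemma~\ref{branches}-i or \eqref{holder}. Then $z$ would lie in $Z_m$. So $y\asymp y_m(t+\theta)$, and Lemma~\ref{branches}-iii applies.
\end{proof}

\section{The nest of neighborhoods}
\subsection{Almost invariance and Green's functions}
The following proposition is proved in Section~\ref{S5}, using only Section~1.

\begin{propo}\label{inv}
There are absolute constants $\varepsilon_0,\delta\in(0,1/2)$ such that for $0\le j\le q_{m+1}$,
\[\text{\rm i.}\quad f^j(B(c,\varepsilon_0r_m))\subset Z_m,\qquad\qquad\text{\rm ii.}\quad f^j(Z_m^\delta)\subset Z_m.\]
\end{propo}

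In particular, an orbit cannot skip a level on its way out:
\begin{equation}\label{exit}
z\in Z_m,\ f(z)\notin Z_m\quad\Longrightarrow\quad d(z,\Gamma_m)\le R_0:=\log(1/\delta).
\end{equation}
Let $G_m$ be the Green's function of $Z_m$ with pole at $0$, extended by zero to $\C$. We call $h_m:=G_m/b_m$ the \emph{depth} at level $m$.

\begin{lem}\label{green}
\begin{itemize}
\item[i.] $G_m\asymp\beta_m$ on $\partial Z_m^{1/2}$, and $G_m\lesssim\beta_m$ at bounded distance from $\Gamma_m$. The harmonic measure of $Z_m$ from $0$ has density $\asymp\beta_m$ with respect to hyperbolic length on $\Gamma_m\subset W$.
\item[ii.] $G_m\circ f^j\ge G_m-C\beta_m$ for $0\le j\le q_{m+1}$.
\end{itemize}
\end{lem}
\begin{proof}
Let $G^\delta$ be the Green's function of $Z_m^\delta$. Let $u(t)$ be the value of $G_m\circ\Pi$ at $\eta(t)+iy_m(t)/2$, and $u^\delta(t)$ the value of $G^\delta\circ\Pi$ at $\eta(t)+i\delta y_m(t)/2$. After rescaling by $1/y_m(t)$, the graphs have bounded $C^2$ norm near $\eta(t)$. By Harnack's inequality, Hopf's lemma and the boundary gradient estimate, the two harmonic measures have densities $\asymp u(t)$ and $\asymp u^\delta(t)$. Their total mass is one, so
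\[\int_0^1u\,dt\asymp\int_0^1u^\delta\,dt\asymp\beta_m.\]

We claim that $u^\delta(t)\lesssim u(t')$ for all $t,t'$. We may assume that $t$ lies in a component $I$ of the complement of $\{-l\theta:0\le l<q_{m+1}\}+\Z$. Choose $j<q_{m+1}$ with $t+j\theta$ within $2\beta_m$ of $t'$ modulo one. The map $\Phi_{t,j}$ is univalent on the slit plane over $\eta(I+j\theta)$. By Lemma~\ref{branches}-iii and Koebe's theorem, its derivative at the midpoint $x$ of this interval is $\asymp y_m(t)/y_m(t')$. For a small absolute $\sigma$, it therefore sends $x+i\sigma y_m(t')$ to a point above $\eta(I)$ of height $\asymp\sigma y_m(t)$. The Schwarz lemma and Proposition~\ref{inv} give $G^\delta\le G_m\circ f^j$. The claim now follows from Harnack's inequality. Integrating it gives $u\gtrsim\beta_m$ and $u^\delta\lesssim\beta_m$.

Let $M$ be the maximum of $G_m$ on $\partial Z_m^\delta$, attained at $\Pi(\zeta)$. The maximum principle gives $G_m\le G^\delta+M$ everywhere. On the ball of radius $R_0+1$ about $\zeta$, the subharmonic function $G_m\circ\Pi$ is at most $M+C\beta_m$, and it vanishes on a definite fraction of the ball. So $M\le(1-1/C)(M+C\beta_m)$, that is, $M\lesssim\beta_m$. This proves i. Part ii follows from $G_m\circ f^j\ge G^\delta\ge G_m-M$.
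\end{proof}

By i and Harnack's inequality, $G_m+\beta_m$ varies by a bounded factor on balls of bounded radius in $W$.

Compose $\zeta\mapsto e^{-2\pi i\bar\zeta}$ with a Riemann map of $Z_m$ fixing $0$. This gives a covering $\varphi_m:\overline\HH\to\overline Z_m\setminus\{0\}$ with $G_m\circ\varphi_m=2\pi\Im$, which we call the \emph{inner coordinate}. Write $z_m(t)=\varphi_m(\xi_m(t))$ with $\xi_m$ continuous and increasing. By Lemma~\ref{green}, $|\xi_m(t)-\xi_m(t')|\asymp|t-t'|$ when $|t-t'|\ge\beta_m$.

\begin{lem}\label{short}
\begin{itemize}
\item[i.] $\varphi_m^{-1}(\overline\ray\cap Z_m)$ lies within $C\beta_m$ of $\xi_m(\theta)+\Z$. Hence $\{h_m>h\}\subset U$ when $h$ exceeds an absolute constant.
\item[ii.] For such $h$, the set $\{h_m>h\}$ contains a ball of definite radius for the hyperbolic metric of $U$. The map $\psi$ sends its center $w_m$ to a point at bounded distance from $\zeta_m(0)$, with hyperbolic derivative $\asymp1$. Here the constants depend on $h$.
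\end{itemize}
\end{lem}
\begin{proof}
Let $p:=\Pi(\tv+iy_m(\theta)/2)$. By the gradient estimate for $G_m$, the part of $\ray$ between $p$ and $\Gamma_m$ has length $\lesssim\beta_m$ in the inner coordinate. By Proposition~\ref{inv}-i, $Z_m$ contains $B(v,\varepsilon_0^2r_m^2)$. By Lemma~\ref{cone}, the part of $\overline\ray$ beyond $z_{m+C}(\theta)$ lies in the concentric disk of half the radius. The arc from $p$ to $z_{m+C}(\theta)$ has bounded hyperbolic length in $Z_m$. This proves i.

Take $w_m:=\varphi_m(\xi_m(\theta)+ihb_m)$. It is at bounded distance from $p$ in $Z_m$, and $\dist(p,\Gamma_m)\asymp r_m^2$. So $|w_m-v|\lesssim r_m^2$, and $\{h_m>h\}$ contains a disk of radius $\asymp r_m^2$ about $w_m$. Hence $|\Pi(\psi(w_m))-c|\asymp r_m$, and ii follows from Lemma~\ref{cone}.
\end{proof}

\subsection{From one level to the next}
The function $G_{m-1}-G_m$ is positive and harmonic on $Z_m$. Let $\tau_m$ be its value at $0$.

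\begin{lem}\label{erosion}
\begin{itemize}
\item[i.] $\beta_{m-1}\lesssim G_{m-1}(z_m(t))\lesssim\beta_{m-1}\log(1+\nu_m(t))$. In particular, $\beta_{m-1}\lesssim\tau_m\lesssim\beta_{m-1}\log(1+a_{m+1})$.
\item[ii.] There is an absolute constant $C_0$ such that $G_{m-1}-G_m\le C_0\tau_m$ everywhere, and $G_{m-1}-G_m\ge\tau_m/C_0$ wherever $G_m\ge\beta_{m-1}$.
\end{itemize}
\end{lem}
\begin{proof}
Put $g(t):=G_{m-1}(z_m(t))$. Since $\lambda_m\le\kappa\lambda_{m-1}$, Lemma~\ref{green}-i and the minimum principle give $g\gtrsim\beta_{m-1}$. By Lemma~\ref{branches}-iii, $z_m(t+j\theta)$ has a preimage under $f^j$ at bounded distance from $z_m(t)$. So Lemma~\ref{green}-ii at level $m-1$ gives
\begin{equation}\label{spread}
g(t+j\theta)\gtrsim g(t),\qquad0\le j\le q_m.
\end{equation}

\emph{Part i.} The points $t_j:=t+j\theta$, $0\le j<q_m$, are $\beta_{m-1}$-separated modulo one, and $\nu_m(t_j)\le\nu_m(t)+1$. Consider the sectors
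\[y_m(t_j)\le|\zeta-\eta(t_j)|\le2y_{m-1}(t_j),\qquad|\arg(\zeta-\eta(t_j))-\pi/2|\le\sigma.\]
For a small absolute $\sigma$ they are disjoint modulo one. The function $G_{m-1}\circ\Pi$ vanishes on their upper arcs, and is at least $M:=g(t)/C$ on their lower arcs. By Lemma~\ref{yoccoz}, each sector contributes $\gtrsim M^2/\log(1+\nu_m(t))$ to the Dirichlet integral of $\min(G_{m-1},M)$. That integral equals $2\pi M$. So $q_mM\lesssim\log(1+\nu_m(t))$.

\emph{Part ii.} Let $I$ be an interval of length $2\beta_{m-1}$. For $0\le j<q_m$, the translates $I-j\theta$ cover $\R/\Z$, and the translates $I+j\theta$ have bounded overlap. By \eqref{spread}, the mean of $g$ over $I$ is $\asymp\int_0^1g\,dt\asymp\tau_m$. Also $g$ varies by a bounded factor on intervals of length $\beta_m$. The Poisson formula in the inner coordinate now gives $G_{m-1}-G_m\asymp\tau_m$ where $G_m\ge\beta_{m-1}$. On the curve $G_m=\beta_{m-1}$ we thus have $G_{m-1}\lesssim\tau_m$. The maximum principle extends this bound to the outside of the curve.
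\end{proof}

\subsection{Visibility}
We say that $z$ \emph{sees} a measurable set $S$ \emph{in} a domain $V$, with constant $C$, if there is a univalent map $\chi:\D\to V$ with $\chi(0)=z$ and $|\chi^{-1}(S)|\ge1/C$. This notion is conformally invariant. By Koebe's theorem it provides a radius $r$ with
\begin{equation}\label{dense}
|S\cap B(z,r)|\ge r^2/C',\qquad B(z,r/C')\subset\chi(\D),
\end{equation}
where $C'$ depends only on $C$.

We now place a square across $\Gamma_m$ at $z_m(t)$. Put $N:=\nu_m(t)$ and fix a small absolute $\varepsilon_1$. Let $\zeta(s)$, $|s|<1$, run at constant hyperbolic speed along the arc of the graph of $\lambda_m$ with center $\zeta_m(t)$ and length $2\varepsilon_1N$. Let $\xi(s)$ be the corresponding inner coordinate. On this arc $\nu_m\asymp N$. So Lemmas~\ref{yoccoz} and~\ref{green} give $\frac{d}{ds}\Re\zeta\asymp\varepsilon_1Ny_m(t)$ and $\frac d{ds}\xi\asymp\varepsilon_1N\beta_m$. Hence
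\[\Theta(s,u):=\begin{cases}\Pi\big(\zeta(s)+i\varepsilon_1Ny_m(t)u\big),&0\le u<1,\\
\varphi_m\big(\xi(s)-i\varepsilon_1N\beta_mu\big),&-1<u\le0,\end{cases}\]
is a quasiconformal embedding of a square, with bounded dilatation. Its image $\Q_t$ lies in $Z_{m-1}$, because $Ny_m(t)\asymp y_{m-1}(t)/N$. Let $S_t^\pm$ be the images of $\{|s|<1/2,\ 1/4<\pm u<1/2\}$. Then
\begin{equation}\label{halves}
S_t^+\subset Z_{m-1}\setminus\overline Z_m,\qquad h_m\gtrsim\nu_m(t)\ \text{ on }S_t^-.
\end{equation}
By Lemma~\ref{short}-i, $\Q_t$ misses $\overline\ray$ if $\dist(t-\theta,\Z)\ge C_1\beta_m$, for a large absolute $C_1$.

By quasiconformality, each of $S_t^\pm$ contains a ball of definite radius at bounded distance from $z_m(t)$, in the hyperbolic metric of $\Q_t$. Let $V\supset\Q_t$ be simply connected, and suppose that $\partial V$ has a point at bounded distance in $W$ from $\Theta(0,1/2)$. Then the hyperbolic metrics of $V$ and $\Q_t$ are comparable at $\Theta(0,1/2)$. Therefore:
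\begin{itemize}
\item[$(*)$] every point at bounded distance from $z_m(t)$ in $V$ sees $S_t^+$ and $S_t^-$ in $V$.
\end{itemize}

\begin{lem}\label{see}
Let $A\ge1$, and let $w\in Z_{m-1}$ satisfy $G_m(w)\le A\beta_{m-1}$. There is $t$ with $h_{m-1}(w)\lesssim\log(1+\nu_m(t))$ such that one of the following holds:
\begin{itemize}
\item[(a)] $w$ sees $S_t^+$ and $S_t^-$ in $Z_{m-1}\cap U$;
\item[(b)] $\nu_m(t)\lesssim1$, and either $w\notin Z_m$ or $|w-v|\lesssim r_m^2$.
\end{itemize}
The constants depend only on $A$.
\end{lem}
\begin{proof}
\emph{Case 1: $w\in Z_m$.} Write $w=\varphi_m(\xi_m(t_0)+iy)$, so that $y\le A\beta_{m-1}$. If $y<\beta_m$, put $t=t_0$. Otherwise move $t_0$ by at most $y$, away from the nearest point of $\{\theta,\dots,q_m\theta\}+\Z$, to obtain $t$ with $\nu_m(t)\beta_m\gtrsim y$. In the inner coordinate, go horizontally from $w$ to $\xi_m(t)+iy$, and then down to $\xi_m(t)$. This path has bounded hyperbolic length in $V_0\setminus\{0\}$, where $V_0:=Z_m\cup\Q_t$. Harnack's inequality and Lemma~\ref{erosion}-i give the bound on $h_{m-1}(w)$.

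If $\dist(t-\theta,\Z)<C_1\beta_m$, then $\nu_m(t)\lesssim1$, and the distances from $z_m(t)$ to $v$ and to $\partial V_0$ are $\lesssim r_m^2$. So (b) holds. Otherwise $V:=V_0\setminus\overline\ray$ is simply connected and contains $\Q_t$. By Lemma~\ref{short}-i the path still has bounded length in $V$. Indeed its vertical part is at inner distance $\gtrsim\nu_m(t)\beta_m$ from the ray. Its horizontal part either passes well above the ray, or has length $\lesssim\beta_m$ and so stays away from it. Now $(*)$ gives (a).

\emph{Case 2: $w\notin Z_m$.} Write $w=\Pi(\eta(t_0)+iy)$, and put $L:=y_{m-1}(t_0)$ and $N:=\min(\nu_m(t_0),L/y)$. Move $t_0$ towards the nearest point of $\{\theta,\dots,q_m\theta\}+\Z$ to obtain $t$ with $\nu_m(t)=N$. If $N$ is bounded, then $y\gtrsim L$ by Lemma~\ref{yoccoz}. Then $h_{m-1}(w)\lesssim1$ and (b) holds.

Suppose $N$ is large. By Lemma~\ref{yoccoz}, $|\eta(t)-\eta(t_0)|\lesssim L/N$, and the upper half of $\Q_t$ has size $\asymp L/N$ in $\HH$. Let $D$ be the box $|\Re\zeta-\eta(t)|<CL/N$, $0<\Im\zeta<CL/N$. The domain $V:=(Z_m\cup\Pi(D))\setminus\overline\ray$ is simply connected, lies in $Z_{m-1}$ and contains $\Q_t$. Also $\Pi(D)$ misses $\ray$, since $\eta(t)$ is at distance $\gtrsim L$ from $\tv+\Z$. Either $t=t_0$ and $y\le L/N$, or $y=L/N$. In both cases $w$ is joined to $z_m(t)$ by a path of bounded hyperbolic length in $\Q_t\cup\Pi(D)$. Harnack's inequality, Lemma~\ref{erosion}-i and $(*)$ finish the proof.
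\end{proof}

\section{Ergodicity and accumulation on the critical point}
\subsection{Cut levels}
Put $T_n:=\sum_{m>n}\tau_m\in(0,\infty]$. By Lemma~\ref{erosion}-ii, the open set $\{G_n>C_0T_n\}$ lies in every $Z_m$, hence in the interior of $H$. Therefore
\begin{equation}\label{fatou}
G_n\le C_0T_n\quad\text{on }J.
\end{equation}
Call an infinite set $\mathcal M$ of levels a set of \emph{cut levels} if there are a constant $A$ and a neighborhood $\mathcal N$ of $v$ such that $G_m\le A\beta_{m-1}$ on $J\cap\mathcal N$ for all $m\in\mathcal M$.

\begin{lem}\label{cut}
For every irrational $\alpha$ there is a set of cut levels.
\end{lem}
\begin{proof}
If $T_n/\beta_{n-1}$ is bounded along a subsequence, use \eqref{fatou}. So assume that $T_n/\beta_{n-1}\to\infty$, which includes the case $T_n=\infty$. By Lemma~\ref{short}-i we can fix $A\ge1$ with $G_n(v)<A\beta_{n-1}$ for all large $n$. Fix a large level $n_*$ and put
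\[s_n:=A\beta_{n-1}+C_0^{-1}\sum_{n_*<k\le n}\tau_k.\]
Then $s_n<\lim_ks_k$ for all $n\ge n_*$. So there are infinitely many $m$ with $s_m\ge s_n$ for all $n\in[n_*,m]$.

Take such an $m$, and suppose that $G_m(w)\ge A\beta_{m-1}$. Downward induction with Lemma~\ref{erosion}-ii gives
\[G_n(w)\ge A\beta_{n-1}+s_m-s_n\ge A\beta_{n-1},\qquad n_*\le n\le m.\]
So $w$ is not in the neighborhood $\mathcal N:=\{G_{n_*}<A\beta_{n_*-1}\}$ of $v$.
\end{proof}

The next lemma is essentially the theorem of Lim \cite{Lim}. It has a short proof in our setting.

\begin{lem}\label{null}
The set $H\cap J$ has zero area.
\end{lem}
\begin{proof}
Let $w\in H\cap J$ with $w\ne0,v$. If $G_m(w)\le\beta_{m-1}$ for infinitely many $m$, then by Lemma~\ref{see} and \eqref{halves}, $w$ sees $W$ in $Z_{m-1}$ for infinitely many $m$. Otherwise Lemma~\ref{erosion}-ii gives $G_n(w)\ge T_n/C_0$ for large $n$. Then $T_n\to0$, and by \eqref{fatou} $w$ sees $\{G_n>C_0T_n\}\subset\C\setminus J$ in $Z_n$. Since $w\in\partial H$, we have $\dist(w,\Gamma_n)\to0$. In both cases \eqref{dense} shows that $w$ is not a density point of $H\cap J$.
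\end{proof}

\subsection{Density near the critical point}
\begin{propo}\label{density}
Let $\mathcal M$ be a set of cut levels. Let $X\subset J$ be measurable, with $f(X)\subset X$ and $|X|>0$. For every $R$, the proportion of $X$ in the hyperbolic ball of radius $R$ about $z_m(0)$ tends to one as $m\to\infty$ in $\mathcal M$.
\end{propo}
\begin{proof}
Suppose that $Y:=\C\setminus X$ fills a fixed proportion of this ball for infinitely many $m\in\mathcal M$. We consider only these $m$. In this proof constants may depend on everything except $m$ and the points involved. Call a point \emph{good} if it sees $Y$ in $W$. Since $f^{-1}(Y)\subset Y$ and $f:f^{-1}(W)\to W$ is a covering, preimages of good points are good, with the same constant.

\medskip
\emph{Step 1. Points at bounded distance from $\Gamma_m\cup\Gamma_{m-1}$ are good.}

Let $n\in\{m-1,m\}$ and $t\in\R$. Choose $j<q_{n+1}$ with $t+j\theta$ within $2\beta_n$ of $\Z$. Then $z_n(t+j\theta)$ is at bounded distance from $z_m(0)$. By Lemma~\ref{branches}-iii, $Y$ has definite hyperbolic area in a ball of bounded radius about $z_n(t)$.

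\medskip
\emph{Step 2. Almost every point of $Z_{m-1}\setminus\overline Z_m$ is good.}

Almost every orbit tends to $\infty$, falls into $\Delta$, or converges to $\pc(f)$ \cite{Ly83}. So almost every orbit leaves this annulus. Let $z$ be its last point before it first leaves. By \eqref{exit} and Lemma~\ref{entry}, either $z$ is at bounded distance from $\Gamma_m\cup\Gamma_{m-1}$, or $z\in\Pi(\cone)$. In the second case $z$ is at bounded distance from $z_m(0)$, by Lemma~\ref{cone}-ii and \eqref{sep}. Now use Step 1.

\medskip
\emph{Step 3. The contradiction.}

By Lemma~\ref{null} there is a density point $x$ of $X$ whose orbit $(x_k)$ stays in $W$ and converges to $H$. Let $k=k(m)$ be the first time with $x_{k+1}\in Z_m$. Then $k\to\infty$ with $m$. We claim that $x_k$ sees the set of good points in $W$.

If $x_k\notin\Pi(\cone)$, this follows from Lemma~\ref{entry} and Step 1. If $x_k\in\Pi(\cone)$, then for large $m$ it is close to $c$, so $x_{k+1}\in J\cap\mathcal N$. Apply Lemma~\ref{see} to $x_{k+1}$. In case (a), pull back by $\Pi\circ\psi:U\to W$ and use Step 2. In case (b) we have $|x_k-c|\lesssim r_m$ and $x_k\notin Z_m$. By Lemma~\ref{cone} and \eqref{sep}, $x_k$ is at bounded distance from $z_m(0)$, and Step 1 applies. This proves the claim.

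Pull back to $x$ and use \eqref{dense}. We obtain a disk $B(x,r)$ with the following property. A definite proportion of its points $y$ are centers of disks $B(y,r_y)$ in which $Y$ has definite density. Moreover $f^k$ is injective on $B(x,r/C)$ and on each $B(y,r_y/C)$. Since $x\in J$ and $k\to\infty$, both $r$ and $\sup r_y$ tend to zero. If some $r_y\ge r$, then $Y$ has definite density in $B(x,2r_y)$. Otherwise it has definite density in $B(x,2r)$, by Vitali's covering lemma. This contradicts the choice of $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Lemma~\ref{cut} and Proposition~\ref{density}, two forward invariant subsets of $J$ of positive area cannot be disjoint. This proves i.

For $r>0$, the points of $J$ whose orbits avoid $B(c,r)$ form a forward invariant set. It misses the unit ball about $z_m(0)$ for large $m$, so it has zero area. Hence the limit set of almost every point of $J$ contains $c$, and so contains $\pc(f)$. The reverse inclusion is the theorem of \cite{Ly83}.
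\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
We first check that the repelling fixed point of $f$ is not in $H$. The fixed external ray lands at that point. If the point were in $H$, a tail of the ray would avoid $\Pi(\cone)$, and so would lift to a curve in $\Psi(\Sigma)$ landing at some $\eta(t)$. Applying $\Psi^{-1}$ would give another lift of a tail, landing at $\eta(t+\theta)$. This is impossible, because $\theta\notin\Z$.

Let $F$ be a quadratic polynomial that is not infinitely renormalizable. If it has no irrationally neutral cycle, its Julia set has zero area, by the theorem of Lyubich and Shishikura \cite{Ly91}. Otherwise let $p$ be the period of that cycle. Then $F^p$ has a quadratic-like restriction that is quasiconformally conjugate to some $P_\alpha$, and the $p$ small Julia sets meet at most at repelling fixed points of $F^p$; see \cite{Mi} and \cite[Chapter 7]{Mc}. By the first paragraph, $\pc(F)$ splits into $p$ disjoint compact pieces, permuted cyclically. An orbit converging to $\pc(F)$ therefore eventually stays, every $p$ steps, in the domain of the restriction. So almost every point of the Julia set lands in the small Julia set. Quasiconformal maps preserve null sets, and Theorem~\ref{A} applies.
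\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}]
By Lemma~\ref{erosion}-i, $T_m\lesssim\beta_m(1+\mathcal B(\alpha_{m+1}))$. So by \eqref{fatou} there are $h$ and an infinite set $\mathcal M$ such that $h_m\le h$ on $J$ for all $m\in\mathcal M$. These are cut levels. By Lemma~\ref{short}-ii, at these levels the Fatou set fills a fixed proportion of a ball of fixed radius about $z_m(0)$. Proposition~\ref{density} with $X=J$ gives $|J|=0$.
\end{proof}

\section{Area of the Julia set}
\subsection{The area that survives}
\begin{propo}\label{trap}
Let $\ell<m$ and $s:=1+\hgt(\ell+1,m+1)$. There is a set $O\subset\HH$ of hyperbolic area at least $C^{-s}$, within distance $Cs$ of $\zeta_\ell(0)$, such that $f(\Pi(O))\subset Z_m$.
\end{propo}
\begin{proof}
Write $D_n(h):=\{h_n>h\}$. We claim that there are absolute constants $\varepsilon_2$ and $h_*$ such that, for $h\ge h_*$:
\begin{itemize}
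\item[(1)] if $a_{n+1}<e^{\varepsilon_2h}$, then $D_{n-1}(h)\subset D_n(h)$;
\item[(2)] if $a_{n+1}\ge e^{\varepsilon_2h}$, then every $w\in D_{n-1}(h)$ sees $D_n(e^{\varepsilon_2h})$ in $U$, with an absolute constant.
\end{itemize}
We choose $\varepsilon_2$ small, and then $h_*$ large. In case (1), Lemma~\ref{erosion} gives on $D_{n-1}(h)$
\[G_n>b_{n-1}\big(h-C(1+\varepsilon_2h)\big)\ge\tfrac34hb_{n-1}\ge hb_n.\]
In case (2) there is nothing to prove if $w$ lies in the open set $D_n(e^{\varepsilon_2h})$. Otherwise $G_n(w)\le a_{n+1}b_n\le4\beta_{n-1}$, and Lemma~\ref{see} gives $t$ with $1+\nu_n(t)\ge e^{h/C}$. This excludes alternative (b). By \eqref{halves}, $S_t^-\subset D_n(e^{\varepsilon_2h})$. The claim follows.

Let $\chi:U\to\D$ be a Riemann map sending to $0$ the point $w_\ell$ of Lemma~\ref{short}-ii, for $h=h_*$. Then $|\chi(D_\ell(h_*))|\gtrsim1$. Start with $h=h_*$ and go through $n=\ell+1,\dots,m$. In case (1) we keep $h$ and lose no area. In case (2) we replace $h$ by $e^{\varepsilon_2h}$. By \eqref{dense} and the Hardy--Littlewood maximal inequality,
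\[|\chi(D_n(e^{\varepsilon_2h}))|\gtrsim|\chi(D_{n-1}(h))|.\]
If $h_*$ is large, each such step at least exponentiates the number $\varepsilon_2h/2$. So the $k$-th occurrence of case (2) has $a_{n+1}\ge\exp^{\circ k}(1)$. Hence case (2) occurs fewer than $s$ times, and $|\chi(Z_m\cap U)|\ge C^{-s}$.

At least half of this area lies within hyperbolic distance $Cs$ of $0$. Let $O$ be the image of that part under $\psi\circ\chi^{-1}$. Lemma~\ref{short}-ii and Koebe's theorem give the required bounds.
\end{proof}

\subsection{The probability of escape}
Assume the arithmetic hypothesis of Theorem~\ref{C}, and put $m_k:=n_k-1$. By dropping initial terms we may take $m_0$ as large as we like.

\begin{propo}\label{stay}
If $C_*$ is large enough, the points of $W$ whose orbits stay in $Z_{m_0}$ form a set of positive area.
\end{propo}
\begin{proof}
Fix a large $K$. Let $E\subset W$ be the set of points whose orbits leave $Z_{m_0}$ without first visiting $Z_{m_K}$. Put $R:=R_0+1$. Let $e_k$ be the supremum of the hyperbolic area of $\Pi^{-1}(E)\cap D$, over hyperbolic balls $D$ of radius $R$ centered on the graph of $\lambda_{m_k}$. By \eqref{sep}, $e_{K+1}=0$. We prove that
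\begin{equation}\label{rec}
e_k\le C_2(e_{k+1}+\omega\,e_{k-1}),\qquad2\le k\le K,
\end{equation}
where $C_2\ge1$ is absolute, and $\omega$ depends only on $C_*$ and tends to $0$ as $C_*\to\infty$.

\medskip
\emph{Step 1. Two types of orbits.}

Fix $k$ and $D$, and let $\zeta\in D\cap\Pi^{-1}(E)$. Follow the orbit of $\Pi(\zeta)$ until it first leaves $Z_{m_{k-1}}$. If it visits $Z_{m_{k+1}}$ on the way, we say that $\zeta$ has type I, and let $n$ be a time on the way at which it is about to leave $Z_{m_{k+1}}$. Otherwise $\zeta$ has type II, and $n$ is the time at which it is about to leave $Z_{m_{k-1}}$. By \eqref{exit}, at time $n$ the orbit is within $R_0$ of $\Gamma_{m_{k+1}}$ or $\Gamma_{m_{k-1}}$, respectively.

Let $\Phi$ be a lift of $f^{-n}$ with $\Phi(\zeta')=\zeta$. Let $B_\zeta$ be the disk about $\zeta$ of radius $|\Phi'(\zeta')|\Im\zeta'/100$. By Koebe's theorem, the enlarged disk $5B_\zeta$ lies in the image of the unit ball about $\zeta'$. Up to time $n$, the orbits coming from $5B_\zeta$ stay within distance one of the orbit of $\Pi(\zeta)$, and hence in $Z_{m_0}$. Those that start in $E$ are therefore still in $E$ at time $n$. By bounded distortion,
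\[|5B_\zeta\cap\Pi^{-1}(E)|\lesssim e_{k\pm1}|B_\zeta|,\]
with $+$ for type I and $-$ for type II. Apply Vitali's covering lemma to each type. We obtain \eqref{rec}, provided that the union $F$ of the disks of type II satisfies $|F|\le\omega|D|$.

\medskip
\emph{Step 2. Type II is rare.}

Put $s:=1+\hgt(n_{k-1},n_{k+2})$, so that $m_{k+2}-m_{k+1}\ge m_k-m_{k-1}\ge C_*^s$. For $m_{k-1}+C\le\ell\le m_k-C$, let $O_\ell$ be the set given by Proposition~\ref{trap} with $m=m_{k+2}$. Let $F_\ell$ be the set of $\zeta$ within distance $Cs$ of $D$ such that the orbit of $\Pi(\zeta)$ makes its first entry into $Z_{m_{k+2}}$ from a point of $\Pi(O_\ell)$.

Let $\zeta\in F$. The orbit of $\Pi(\zeta)$ starts in $Z_\ell$, and leaves it before visiting $Z_{m_{k+1}+C}$. So at some such time $n$ it is within $R_0$ of a point $z_\ell(t)$. Let $\Phi$ be the lift of $f^{-n}$ that sends the corresponding point near $\zeta_\ell(t)$ to $\zeta$. Choose $j<q_{\ell+1}$, and the representative of $t$ modulo one, so that $|t+j\theta|\le2\beta_\ell$. By Lemma~\ref{branches}-iii and Koebe's theorem, the set $\Phi(\Phi_{t,j}(O_\ell))$ has density at least $C^{-s}$ in a Euclidean disk about $\zeta$.

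The orbits coming from this set stay within $Cs$ of the orbit of $\Pi(\zeta)$ up to time $n$, and within $Cs$ of $\Gamma_\ell$ for $j$ more steps. By \eqref{sep} they avoid $Z_{m_{k+2}}$ during this time. They enter it at the next step. So the set lies in $F_\ell$, and the maximal inequality gives $|F|\le C^s|F_\ell|$.

By \eqref{sep}, the sets $\Pi(O_\ell)$ are disjoint when the levels $\ell$ are $Cs$ apart. The corresponding sets $F_\ell$ are then disjoint too. Their total area is at most $C^s|D|$, and we can choose at least $C_*^s/(Cs)$ such levels. Hence $|F|\le(C/C_*)^s|D|$, which proves \eqref{rec}.

\medskip
\emph{Step 3. Solving the recursion.}

Choose $C_*$ so that $\omega\le1/(4C_2^2)$. If $e_{k+1}\le e_k/(2C_2)$, then \eqref{rec} gives $e_k\le e_{k-1}/(2C_2)$. Starting from $e_{K+1}=0$, we get $e_k\lesssim2^{-k}$, uniformly in $K$. As $K\to\infty$, the sets $E$ increase to the set of all points whose orbits leave $Z_{m_0}$. For large $k$ this set fills less than half of the ball of radius $R$ about $z_{m_k}(0)$.
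\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The points in Proposition~\ref{stay} have bounded orbits. In the Cremer case they therefore lie in $J$. In the Siegel case, $c\notin\partial\Delta$ implies $v\notin\partial\Delta$, so $\overline\Delta\subset U$. The second component $\Pi(\psi(\Delta))$ of $f^{-1}(\Delta)$ is then compactly contained in $W$, and we take $m_0$ so large that it misses $Z_{m_0}$. An orbit that starts in $W$ and stays in $Z_{m_0}$ never enters $\Delta$, so it lies in $J$.
\end{proof}

\section{Proof of almost invariance}\label{S5}
\subsection{A disk about the critical point}
\begin{proof}[Proof of Proposition~\ref{inv}-i]
Put $Q:=q_{m+1}$. Let $Y_n$ be the plane punctured at the points $f^l(c)$ and $f^l(z_m(0))$, $0\le l\le n$. Let $\rho_n$ be its hyperbolic density, equal to $+\infty$ at the punctures, and let $\rho_W$ be that of $W$. The map $f:f^{-1}(Y_{n+1})\to Y_{n+1}$ is a covering, and $f^{-1}(Y_{n+1})\subset Y_n$. The Schwarz lemma and the Gauss--Bonnet formula give
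\begin{equation}\label{gb}
\rho_{n+1}\ge\rho_n,\qquad f^*\rho_{n+1}\ge\rho_n,\qquad\int_\C\rho_n^2\le2\pi(2n+1).
\end{equation}

\emph{Step 1.} By Lemma~\ref{cone}-iii, $\rho_0\gtrsim1/r_m\asymp\rho_W$ at bounded distance from $z_m(0)$. Every point of $\Gamma_m$ is at bounded distance from some $z_m(j\theta)$ with $0\le j<Q$. Lemma~\ref{branches}-iii for $\Phi_{0,j}$ and \eqref{gb} give
\[\rho_Q\gtrsim\rho_W\quad\text{on }\Gamma_m.\]

\emph{Step 2.} Suppose that $f^j(B(c,\varepsilon r_m))\not\subset Z_m$ for some $j\le Q$. Since $Z_m$ contains all critical values of $f^j$, the set $f^{-j}(\Gamma_m)$ is a Jordan curve around $H$. It meets $B(c,\varepsilon r_m)$. By Lemma~\ref{cone}-iv it therefore meets each circle $|z-c|=r_n$ with $m\le n<m+L$, where $L\ge\log(1/\varepsilon)/C-C$.

Let $\rho:=(f^j)^*\rho_Q$. This is the hyperbolic density of a finitely punctured plane, with a puncture at $c$. At a point where the curve meets the circle, Step 1 gives
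\[\rho\gtrsim(f^j)^*\rho_W\ge\rho_W\gtrsim1/r_n.\]
If the annulus $r_n/M<|z-c|<Mr_n$ contained no puncture, we would have $\rho\lesssim1/(r_n\log M)$ at that point. So there is a second puncture at distance $\asymp r_n$ from $c$. Comparing with the twice punctured plane, we get $\rho\gtrsim\rho_W$ at bounded distance from $z_n(0)$, for each of these $L$ levels.

\medskip
\emph{Step 3.} For $j\le j'<j+Q$ we have $(f^{j'})^*\rho_{2Q}\ge\rho$, by \eqref{gb}. Since $j'\le2q_{n+1}$, Lemma~\ref{branches}-iii applies to $\Phi_{0,j'}$ at level $n$. It shows that $\rho_{2Q}\gtrsim\rho_W$ on the unit ball about $z_n(j'\theta)$. These $LQ$ balls have bounded overlap, as noted after \eqref{sep}. Hence
\[LQ\lesssim\int_\C\rho_{2Q}^2\lesssim Q.\]
So $L$ is bounded, and $\varepsilon$ is at least an absolute constant. Any smaller $\varepsilon_0$ works.
\end{proof}

\subsection{The remaining points}
\begin{proof}[Proof of Proposition~\ref{inv}-ii]
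Say that $\zeta\in\HH$ is $\sigma$-\emph{close} to $t$ if $|\zeta-\eta(t)|\le\sigma y_m(t)$. We claim that for every $\sigma>0$ there is $\sigma'>0$, depending only on $\sigma$, with the following property. Suppose that $j=1$, or that no time $0\le l<j$ is critical for $t$. If $\zeta$ is $\sigma'$-close to $t$, then either $\Pi(\zeta)\in B(c,\varepsilon_0r_m)$, or $f^j(\Pi(\zeta))=\Pi(\zeta')$ with $\zeta'$ $\sigma$-close to $t+j\theta$.

If there is no critical time, this follows from Lemma~\ref{branches}-i and the $1/4$-theorem. So let $j=1$ and $|t|<2\beta_m$, and fix $s$ small in terms of $\sigma$. If $|\eta(t)|\ge sy_m(0)$, then \eqref{holder} bounds from below, in terms of $s$, both the rescaled distance from $\eta(t+\theta)$ to $\tv$ and the rescaled derivative of $\Psi_\pm$ there. The $1/4$-theorem applies again.

If $|\eta(t)|<sy_m(0)$, we may assume that $|\zeta|\le2sy_m(0)$. If $\zeta\in\cone$, then $\Pi(\zeta)\in B(c,\varepsilon_0r_m)$, by Lemmas~\ref{yoccoz} and~\ref{cone}. Otherwise $\zeta=\Psi_+(\zeta')$ with $\zeta'\in\Sigma$, or $\zeta=\Psi_-(\zeta')$ with $\zeta'\in\Sigma-1$. For large $m$ the point $\zeta'$ is near $\tv$. Lemma~\ref{branches}-ii and \eqref{holder} show that both $\zeta'$ and $\eta(t+\theta)$ lie within $Cs^{1/C}y_m(\theta)$ of $\tv$. This proves the claim.

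A time interval of length $j\le q_{m+1}$ splits into a bounded number of stretches to which the claim applies. Start with $\sigma$ so small that $\sigma$-close points project into $Z_m$. Apply the claim that number of times, and let $\delta$ be the final constant. A point of $Z_m^\delta\setminus H$ is the projection of a point that is $\delta$-close to some $t$. Either its $j$-th iterate is the projection of a $\sigma$-close point, or its orbit passes through $B(c,\varepsilon_0r_m)$ earlier and part i applies. In both cases the $j$-th iterate lies in $Z_m$. Finally, points of $H$ stay in $H$.
\end{proof}

\end{document}
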